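\documentclass[10pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage{times}

\title{A short proof of the reverse Alexandrov--Fenchel inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[lemma]{Remarks}

\begin{document}
\maketitle

\begin{abstract}
A conjecture going back to Betke and Weil gives a sharp upper bound for the mixed volume $V(K_1[\alpha_1],\ldots,K_m[\alpha_m])$ by a multiple of $V_{\alpha_1}(K_1)\cdots V_{\alpha_m}(K_m)$. B\"or\"oczky and Hug (2022) proved this bound, allowing additional copies of the unit ball and determining the equality cases, when at most one of the bodies is not a zonoid. We give a short, elementary proof of their theorem. The Cartesian product of the bodies is deformed linearly into their Minkowski sum, and one integration by parts shows that the relevant quantity does not increase along the way. The same formula yields the equality cases. Zonoids play no role in the argument, so it proves the conjecture for all convex bodies.
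\end{abstract}

\section{Introduction}

The volume of a Minkowski combination of convex bodies (non-empty compact convex sets) in $\R^n$ is a polynomial in the scaling factors, and its normalized coefficients are the mixed volumes $V(K_1,\ldots,K_n)$. An argument $K$ which is repeated $j$ times is written as $K[j]$. If $B^n$ is the Euclidean unit ball and $\kappa_n$ is its volume, with $\kappa_0=1$, then the intrinsic volumes of $K$ are
\begin{equation}\label{intrinsic}
V_j(K)=\frac{1}{\kappa_{n-j}}\binom{n}{j}V(K[j],B^n[n-j]),\qquad j=0,\ldots,n.
\end{equation}
They are continuous and monotone under inclusion, and they take the same values on congruent bodies, whatever the dimension of the ambient space. If $\dim(K)\le j$, then $V_j(K)$ is the $j$-dimensional Lebesgue measure $\lambda_j(K)$. These facts, and the basic properties of polytopes and nearest point maps used below, can be found in \cite{Sch14}.

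The Alexandrov--Fenchel inequality leads to lower bounds for mixed volumes. The following upper bound was proposed by Betke and Weil \cite{BW} and put into this form by B\"or\"oczky and Hug \cite{BH22}.

\begin{conj}\label{conjBW}
Let $K_1,\ldots,K_m$ be convex bodies in $\R^n$, and let $\alpha_1,\ldots,\alpha_m$ be positive integers with sum $n$. Then
$$
\binom{n}{\alpha_1,\ldots,\alpha_m}V(K_1[\alpha_1],\ldots,K_m[\alpha_m])\le V_{\alpha_1}(K_1)\cdots V_{\alpha_m}(K_m).
$$
Among bodies with $\dim(K_i)\ge\alpha_i$ for all $i$, equality occurs precisely when their affine hulls are pairwise orthogonal and have dimensions $\alpha_1,\ldots,\alpha_m$.
\end{conj}

The planar case is due to Betke and Weil \cite{BW}, and the case $m=2$, $\alpha_1=1$ to B\"or\"oczky and Hug \cite{BH20}. Extending results of Hug, Schneider \cite{HS11} and of Artstein-Avidan, Florentin, Ostrover \cite{AFO}, the main theorem of \cite{BH22} deals with zonoids, that is, with limits of finite sums of segments.

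\begin{theo}[B\"or\"oczky, Hug {\cite[Theorem 1.3]{BH22}}]\label{thmBH}
Let $K$ be a convex body and let $Z_1,\ldots,Z_m$ be zonoids in $\R^n$. For integers $0\le\gamma\le\beta\le n$ and positive integers $\alpha_1,\ldots,\alpha_m$ with sum $n-\beta$,
$$
\binom{n}{\gamma,\beta-\gamma,\alpha_1,\ldots,\alpha_m}
V(K[\gamma],B^n[\beta-\gamma],Z_1[\alpha_1],\ldots,Z_m[\alpha_m])
\le\kappa_{\beta-\gamma}V_\gamma(K)\prod_{i=1}^mV_{\alpha_i}(Z_i).
$$
Suppose that $\dim(K)\ge\gamma$ and $\dim(Z_i)\ge\alpha_i$ for all $i$. Then equality is equivalent to the pairwise orthogonality of the affine hulls of $K,Z_1,\ldots,Z_m$, where $K$ is omitted if $\gamma=0$. For $\gamma=\beta$, equality also forces each of these bodies to have dimension equal to its multiplicity.
\end{theo}

The purpose of this note is to give a simpler proof of Theorem~\ref{thmBH}. Since the proof treats all bodies alike, we state the result without the assumption on zonoids.

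\begin{theo}\label{main}
Let $K_1,\ldots,K_m$ be convex bodies in $\R^n$, and let $\alpha_1,\ldots,\alpha_m$ be positive integers with sum $k\le n$. Then
\begin{equation}\label{mainineq}
\frac{1}{\kappa_{n-k}}\binom{n}{\alpha_1,\ldots,\alpha_m,n-k}
V(K_1[\alpha_1],\ldots,K_m[\alpha_m],B^n[n-k])
\le\prod_{i=1}^mV_{\alpha_i}(K_i).
\end{equation}
Suppose that $\dim(K_i)\ge\alpha_i$ for all $i$. Then equality is equivalent to the pairwise orthogonality of the affine hulls of $K_1,\ldots,K_m$. For $k=n$, equality also forces $\dim(K_i)=\alpha_i$ for all $i$.
\end{theo}

\begin{remarks}\leavevmode
\begin{enumerate}
\item[(a)] Theorem~\ref{thmBH} is Theorem~\ref{main} for the bodies $K,Z_1,\ldots,Z_m$ (without $K$ if $\gamma=0$), where $n-k=\beta-\gamma$. The case $k=n$ of Theorem~\ref{main} is Conjecture~\ref{conjBW}. It contains the reverse Minkowski inequality of \cite{BH20} and its extension \cite[Theorem 1.5]{BH22}. The separate stability theorems of \cite{BH20,BH22} are not reproved here.

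\item[(b)] The proof in \cite{BH22} writes the mixed volume as an integral over Grassmannians with respect to the projection generating measures of the zonoids. It then compares the intrinsic volumes of a body with those of its projections, which is done by Steiner symmetrization. The equality cases require the equality conditions for Steiner symmetrization, the Crofton formula and the supports of the generating measures. Here all of these tools are replaced by one differentiation formula, Lemma~\ref{variation}.

\item[(c)] Lemma~\ref{variation} says that certain sums of face volumes times external angles can be differentiated as if the angles were constant. Identities of this kind go back to Schl\"afli; see Cheeger, M\"uller, Schrader \cite{CMS} and Schlenker, Souam \cite{SS} for higher order versions. We claim no novelty for this principle. We derive the version we need from Hadwiger's integral \cite{Had75} for the Wills functional. A related differentiation of the distance function, followed by polynomial interpolation, appears in Ghomi \cite[Appendix B]{Gho}.

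\item[(d)] Linear interpolation of scalar products is familiar from Gaussian comparison inequalities. Alexander \cite{Ale85} combined motions in a space of higher dimension with Schl\"afli's formula to study the mean width under contractions. Intrinsic volumes do not increase under linear contractions (Paouris, Pivovarov \cite{PP}), and Mourtada \cite{Mou} proved a contraction principle for the Wills functional. The map $(x_1,\ldots,x_m)\mapsto x_1+\cdots+x_m$ used below has norm $\sqrt m$, so it is not a contraction. What matters is that it does not increase the volume of any face of a product of polytopes. Product spaces are also used, in a different way, in the proof of Godbersen's inequality by Kotrbat\'y and Mouamine \cite{KM}.

\item[(e)] The correlation inequalities of Huh, Micha{\l}ek, Wang and Xiao \cite{HMWX} bound mixed volumes from above with the help of an arbitrary reference body. Choosing $B^n$ as this body gives the inequality of Conjecture~\ref{conjBW} with the additional factor $\kappa_n^{1-m}\prod_{i}\kappa_{n-\alpha_i}$ on the right.
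\end{enumerate}
\end{remarks}

\section{Mixed volumes and the Wills functional}

This section fixes notation and recalls some classical formulas. For a convex body $K\subset\R^d$, let $L(K)$ be the linear subspace parallel to its affine hull, and let $\Pi_K$ be the orthogonal projection onto $L(K)$. The Wills functional of $K$ is
\begin{equation}\label{wills}
W(K)=\sum_{j=0}^dV_j(K)=\int_{\R^d}e^{-\pi\dist(x,K)^2}\,dx.
\end{equation}
The second equality \cite{Had75} follows by integrating the Steiner formula $\lambda_d(K+rB^d)=\sum_j\kappa_{d-j}r^{d-j}V_j(K)$ against $2\pi re^{-\pi r^2}dr$ on $(0,\infty)$. By Fubini's theorem, $W$ is multiplicative on Cartesian products.

Let $V_\alpha(K_1,\ldots,K_m)$ denote the left side of \eqref{mainineq}. For a polynomial in $s_1,\ldots,s_m>0$, we write $[s^\alpha]$ for its coefficient of $s_1^{\alpha_1}\cdots s_m^{\alpha_m}$. The two sides of \eqref{mainineq} are
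\begin{align}
V_\alpha(K_1,\ldots,K_m)&=[s^\alpha]\,W(s_1K_1+\cdots+s_mK_m),\label{sum}\\
V_{\alpha_1}(K_1)\cdots V_{\alpha_m}(K_m)&=[s^\alpha]\,W(s_1K_1\times\cdots\times s_mK_m).\label{product}
\end{align}
Here \eqref{sum} follows from \eqref{intrinsic} and the multilinearity of mixed volumes, and \eqref{product} from the multiplicativity of $W$. On polynomials of bounded degree, $[s^\alpha]$ is a fixed linear combination of finitely many point evaluations. Hence it commutes with limits and derivatives with respect to a parameter.

Now let $P\subset\R^d$ be a polytope. Its faces $F$ are understood to be non-empty and to include $P$, and $N(P,F)\subset L(F)^\perp$ is the normal cone at $F$. The sets $\relint F+N(P,F)$ form a partition of $\R^d$. The nearest point map of $P$ sends $y+z$ to $y$ for $y\in\relint F$ and $z\in N(P,F)$, so its derivative equals $\Pi_F$ almost everywhere on the part belonging to $F$. If $\dim(F)=j$, this part contributes
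\begin{equation}\label{weight}
w(P,F)=\lambda_j(F)\int_{N(P,F)}e^{-\pi\|z\|^2}\,\lambda_{d-j}(dz)
\end{equation}
to the integral in \eqref{wills}. Thus $W(P)=\sum_Fw(P,F)$, and by homogeneity $V_j(P)=\sum_{\dim(F)=j}w(P,F)$. The faces of a product of polytopes are the products of their faces, and the weights \eqref{weight} multiply.

Finally, if $A$ is a symmetric matrix with all eigenvalues in $[1/a,a]$, where $a\ge1$, then
\begin{equation}\label{compare}
a^{-2d}\,w(P,F)\le w(AP,AF)\le a^{2d}\,w(P,F).
\end{equation}
Indeed, $\lambda_j(AF)\ge a^{-j}\lambda_j(F)$ and $N(AP,AF)=A^{-1}N(P,F)$. In the integral over this cone, the Jacobian of $A^{-1}$ and the bound $\|A^{-1}z\|\le a\|z\|$ each cost at most a factor $a^{d-j}$. This proves the left inequality, and applying it to $A^{-1}$ and $AP$ gives the right one.

\section{Proof of Theorem~\ref{main}}

Let $P_1,\ldots,P_m$ be polytopes in $\R^n$, $m\ge 1$, and put $P=P_1\times\cdots\times P_m\subset\R^d$ with $d=mn$. Let $\cF_\alpha$ be the set of faces $F=F_1\times\cdots\times F_m$ of $P$ with $\dim(F_i)=\alpha_i$ for all $i$. Given a symmetric $d\times d$ matrix $H$, we define
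$$
A_t=(I+tH)^{1/2},\qquad w_t(F)=w(A_tP,A_tF),\qquad
f(t)=[s^\alpha]\,W\big(A_t(s_1P_1\times\cdots\times s_mP_m)\big).
$$
The function $f$ is continuous on the interval where $I+tH$ is positive semidefinite. For a face $F$ of $P$, let $H_F=U^\top HU$, where the columns of $U$ form an orthonormal basis of $L(F)$. The eigenvalues of $H_F$ do not depend on the choice of this basis.

\begin{lemma}\label{variation}
If $I+tH$ is positive definite, then
$$
f'(t)=\frac12\sum_{F\in\cF_\alpha}w_t(F)\,\tr\big(H_F(I+tH_F)^{-1}\big).
$$
\end{lemma}

\begin{proof}
Let $p_t$ be the nearest point map of $A_tP$, and put $g_t(x)=e^{-\pi\dist(x,A_tP)^2}$ and $C=A_t'A_t^{-1}$. For fixed $x$, the number $\dist(x,A_tP)^2$ is the minimum of $\varphi(t,y)=\|x-A_ty\|^2$ over $y\in P$. The minimizer $y_t=A_t^{-1}p_t(x)$ is unique, and hence continuous in $t$. From
$$
\varphi(\tau,y_\tau)-\varphi(t,y_\tau)\le\varphi(\tau,y_\tau)-\varphi(t,y_t)\le\varphi(\tau,y_t)-\varphi(t,y_t)
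$$
we see that the minimum may be differentiated with the minimizer held fixed. The same applies to differentiation in $x$. Therefore
$$
\nabla g_t=-2\pi g_t\,(x-p_t),\qquad
\partial_tg_t=2\pi g_t\,\langle x-p_t,Cp_t\rangle=-\langle\nabla g_t,Cp_t\rangle.
$$
The map $p_t$ is bounded and Lipschitz, and $g_t$ has Gaussian decay, locally uniformly in $t$. So we may differentiate \eqref{wills} under the integral sign and integrate by parts, which gives
\begin{equation}\label{parts}
\frac{d}{dt}W(A_tP)=\int_{\R^d}g_t\,\dv(Cp_t)\,dx=\sum_Fw_t(F)\,\tr(C\,\Pi_{A_tF}),
\end{equation}
where $F$ runs through all faces of $P$. Since $\Pi_{A_tF}=A_tU(I+tH_F)^{-1}U^\top A_t$ and $A_tCA_t=A_tA_t'=\frac12H$, we have
$$
\tr(C\,\Pi_{A_tF})=\tfrac12\tr\big(H_F(I+tH_F)^{-1}\big).
$$
Now replace each $P_i$ by $s_iP_i$ with $s_i>0$. This changes neither $L(F)$ nor $N(P,F)$, and it multiplies $w_t(F)$ by $\prod_is_i^{\dim(F_i)}$. Applying $[s^\alpha]$ to \eqref{parts} proves the lemma.
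\end{proof}

We first use the lemma to prove \eqref{mainineq} for polytopes. We keep a remainder term, which is needed only for the equality cases. For a polytope $Q\subset\R^n$ and $1\le j\le\dim(Q)$, let
$$
T_j(Q)=\frac1{V_j(Q)}\sum_{\dim(G)=j}w(Q,G)\,\Pi_G,
$$
where $G$ runs through the $j$-faces of $Q$. As a convex combination of orthogonal projections, $T_j(Q)$ is positive semidefinite and has norm at most $1$. Recall that positive semidefinite matrices $R,S$ satisfy $\tr(RS)\ge0$, with equality only if $RS=0$, since $\tr(RS)$ is the sum of the squared entries of $R^{1/2}S^{1/2}$.

\begin{prop}\label{polytopes}
If $m\ge2$ and $\dim(P_i)\ge\alpha_i$ for all $i$, then with $c=1/(16m^{mn+1})$ we have
$$
V_\alpha(P_1,\ldots,P_m)\le
\Big(1-c\sum_{i\ne j}\tr\big(T_{\alpha_i}(P_i)T_{\alpha_j}(P_j)\big)\Big)\prod_{i=1}^mV_{\alpha_i}(P_i).
$$
\end{prop}

\begin{proof}
Define $H$ by $\langle Hx,x\rangle=\sum_{i\ne j}\langle x_i,x_j\rangle$ for $x=(x_1,\ldots,x_m)\in(\R^n)^m$. For $t\in[0,1]$,
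$$
\|A_tx\|^2=(1-t)\|x\|^2+t\,\|x_1+\cdots+x_m\|^2,
$$
so the eigenvalues of $I+tH$, and hence those of $I+tH_F$, lie in $[1-t,m]$. Moreover, $A_1$ maps $s_1P_1\times\cdots\times s_mP_m$ onto a congruent copy of $s_1P_1+\cdots+s_mP_m$. By \eqref{sum} and \eqref{product},
$$
f(0)=V_{\alpha_1}(P_1)\cdots V_{\alpha_m}(P_m),\qquad f(1)=V_\alpha(P_1,\ldots,P_m).
$$

Let $F\in\cF_\alpha$, and let the columns of $U_i$ form an orthonormal basis of $L(F_i)$. In the resulting basis of $L(F)$, the diagonal blocks of $H_F$ vanish and the other blocks are $U_i^\top U_j$. The eigenvalues $\mu_1,\ldots,\mu_k$ of $H_F$ therefore satisfy
$$
\sum_r\mu_r=0,\qquad \sum_r\mu_r^2=\sum_{i\ne j}\tr(\Pi_{F_i}\Pi_{F_j}).
$$
For $t\in[0,1)$ it follows that
$$
\tr\big(H_F(I+tH_F)^{-1}\big)=\sum_r\Big(\mu_r-\frac{t\mu_r^2}{1+t\mu_r}\Big)
\le-\frac tm\sum_{i\ne j}\tr(\Pi_{F_i}\Pi_{F_j})\le0.
$$
By Lemma~\ref{variation}, $f$ is non-increasing on $[0,1]$. This already proves \eqref{mainineq} for $P_1,\ldots,P_m$.

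For $t\in[0,\frac12]$, estimate \eqref{compare} with $a=\sqrt m$ gives $w_t(F)\ge m^{-d}\prod_lw(P_l,F_l)$, and so
$$
-f'(t)\ge\frac{t}{2m^{d+1}}\sum_{i\ne j}\sum_{F\in\cF_\alpha}\tr(\Pi_{F_i}\Pi_{F_j})\prod_{l=1}^mw(P_l,F_l)
=\frac{t\,f(0)}{2m^{d+1}}\sum_{i\ne j}\tr\big(T_{\alpha_i}(P_i)T_{\alpha_j}(P_j)\big).
$$
It remains to integrate over $[0,\frac12]$ and to use $f(1)\le f(\frac12)$.
\end{proof}

A second application of Lemma~\ref{variation} shows that the matrices $T_j$ lose no direction in the limit.

\begin{lemma}\label{limit}
Let $Q_\nu$ be $n$-dimensional polytopes converging to a convex body $K\subset\R^n$. If $1\le j\le\dim(K)$ and $T_j(Q_\nu)\to R$, then $L(K)\subset\im R$.
\end{lemma}

\begin{proof}
Since $R$ is symmetric, it suffices to show that every unit vector $u\in\ker R$ is orthogonal to $L(K)$. We apply Lemma~\ref{variation} with $m=1$, $\alpha_1=j$, $P=Q_\nu$ and $H=uu^\top$, so that $f(t)=V_j(A_tQ_\nu)$. For $t\ge0$, the trace in that lemma is at most $\tr H_F=\langle\Pi_Fu,u\rangle$, and $w_t(F)\le(1+t)^nw_0(F)$ by \eqref{compare}. Integration gives
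$$
V_j(A_tQ_\nu)-V_j(Q_\nu)\le\tfrac12\,t(1+t)^n\,V_j(Q_\nu)\,\langle T_j(Q_\nu)u,u\rangle.
$$
Letting $\nu\to\infty$, we get $V_j(A_tK)\le V_j(K)$ for all $t\ge0$. Every $j$-dimensional simplex $\Delta\subset K$ thus satisfies
$$
\lambda_j(\Delta)\sqrt{1+t\|\Pi_\Delta u\|^2}=\lambda_j(A_t\Delta)\le V_j(A_tK)\le V_j(K)\qquad\text{for all }t\ge0,
$$
which forces $u\perp L(\Delta)$. Any two points of $K$ lie in such a simplex, and hence $u\perp L(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $m\le1$, inequality \eqref{mainineq} is an identity and the orthogonality condition is void, so let $m\ge2$. For each $i$, choose $n$-dimensional polytopes $P_{i,\nu}$ converging to $K_i$. Proposition~\ref{polytopes} and the continuity of mixed volumes yield \eqref{mainineq}.

If $L(K_1),\ldots,L(K_m)$ are pairwise orthogonal, then $s_1K_1+\cdots+s_mK_m$ is congruent to $s_1K_1\times\cdots\times s_mK_m$, and equality follows from \eqref{sum} and \eqref{product}.

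Conversely, suppose that equality holds and that $\dim(K_i)\ge\alpha_i$ for all $i$, so that both sides of \eqref{mainineq} are positive. After passing to a subsequence, $T_{\alpha_i}(P_{i,\nu})$ converges to a positive semidefinite matrix $R_i$ for each $i$. In the limit, Proposition~\ref{polytopes} gives $\sum_{i\ne j}\tr(R_iR_j)\le0$. Hence $R_iR_j=0$ for $i\ne j$, that is, the images of $R_1,\ldots,R_m$ are pairwise orthogonal. By Lemma~\ref{limit}, so are $L(K_1),\ldots,L(K_m)$. In particular, $k\le\sum_i\dim(K_i)\le n$, and for $k=n$ this gives $\dim(K_i)=\alpha_i$ for all $i$.
\end{proof}

\end{document}
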